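\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\CO{{\cal O}}
\def\mR{{\mathbb R}}
\def\bP{{\bf P}}
\def\beginProof{\par{\bf Proof. }}
\def\endProof{\qed\par\smallskip}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}

\title{On the Chern numbers of subvarieties of abelian varieties
in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to scaling and closure, the Chern numbers of the smooth
$n$-dimensional subvarieties of any abelian variety of dimension $>2n$ in
positive characteristic: they are those of arbitrary globally generated
vector bundles. We deduce all the linear inequalities between the Euler
characteristics of their sheaves of differential forms. In particular, the
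Green-Lazarsfeld inequality $\chi(X,\omega_X)\geqslant0$ fails in every
positive characteristic and every dimension $n\geqslant4$.
\end{abstract}

\section{Introduction}
\label{intro}

Let $k$ be an algebraically closed field. By a variety we mean an integral
projective scheme over $k$. Let $X$ be a smooth subvariety of dimension
$n\geqslant1$ of an abelian variety. If $k$ has characteristic zero, the
generic vanishing theorems of Green and Lazarsfeld \cite{GL} (for $i=0,n$)
and of Popa and Schnell \cite{PS} (for all $i$) imply that
\begin{equation}
\chi^i(X):=(-1)^{n-i}\chi(X,\Omega_X^i)\geqslant0
\qquad(0\leqslant i\leqslant n).
\label{gv}
\end{equation}
Here $\chi^0(X)=\chi^n(X)=\chi(X,\omega_X)$. The Riemann-Roch theorem turns
(\ref{gv}) into inequalities between the Chern numbers of $X$. The
Miyaoka-Yau inequality and the Severi inequality of Barja \cite{Barja} and
T.~Zhang \cite{TZhang} are further restrictions of this kind. We shall
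determine which restrictions remain in positive characteristic.

We use the following notation. Let $\Lambda_n$ be the real vector space of
polynomials in $c_1,\dots,c_n$ which are homogeneous of degree $n$ when $c_i$
is given degree $i$. A vector bundle $E$ of any rank on a variety $Z$ of
dimension $n$ defines a linear form
$$
\gamma(Z,E):\Lambda_n\to\mR,\qquad P\mapsto\int_Z P(E),
$$
which records all its Chern numbers. For a smooth variety $X$ we put
$\gamma(X):=\gamma(X,\Omega_X)$. Thus the Chern classes of $X$ will always be
those of its {\it cotangent} bundle.

The Schur polynomials $s_\lambda:=\det(c_{\lambda_i-i+j})$, where $\lambda$
runs through the partitions of $n$, form a basis of $\Lambda_n$. If $E$ is
globally generated, then
\begin{equation}
\int_Z s_\lambda(E)\geqslant0
\label{schur}
\end{equation}
in any characteristic (see \cite{FL} and \cite[Ex. 12.1.7]{Fulton}). This
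applies to the cotangent bundle of a smooth subvariety of an abelian variety.
Our main result says that in positive characteristic the ratios of Chern
numbers see nothing of such a cotangent bundle, in the limit, beyond the fact
that it is globally generated.

\begin{theor}
\label{main}
Suppose that $k$ has characteristic $p>0$. Let $M$ be a smooth variety of
dimension $>2n$, and let $E$ be a globally generated vector bundle on a
variety $Z$ of dimension $n$. Then there are positive integers $b$ and $d$
and, for every power $q$ of $p$, a smooth $n$-dimensional subvariety
$X_q\subset M$ with ample cotangent bundle, such that
\begin{equation}
\gamma(X_q)=d\,q^b\,\gamma(Z,E)+O(q^{b-1})
\label{approx}
\end{equation}
as $q\to\infty$.
\end{theor}

In the next two statements, $A$ is any abelian variety of dimension $>2n$ over
an algebraically closed field of characteristic $p>0$. It may for instance be
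ordinary or simple. Let ${\cal S}$ be the set of its smooth subvarieties of
dimension $n$. Both statements remain true if ${\cal S}$ is replaced by the
subset of those with ample cotangent bundle.

\begin{cor}
\label{cone}
{\rm (a)} The following two subsets of the dual of $\Lambda_n$ have the same
closure: the positive multiples of the $\gamma(X)$ with $X\in{\cal S}$, and
the positive multiples of the $\gamma(Z,E)$ with $E$ globally generated and
$\dim Z=n$.

{\rm (b)} An element $P\in\Lambda_n$ satisfies $\int_XP(\Omega_X)\geqslant0$
for all $X\in{\cal S}$ if and only if it is a linear combination of Schur
polynomials with non-negative coefficients.
\end{cor}

Part (a) also covers non-linear inequalities: any non-strict homogeneous
polynomial inequality between Chern numbers which holds on ${\cal S}$ holds
for all globally generated bundles. For the numbers $\chi^i$, viewed as
elements of $\Lambda_n$ by the Riemann-Roch theorem, the outcome is the
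following.

\begin{theor}
\label{chi}
Let $n\geqslant2$.

{\rm (a)} A real linear combination of $\chi^0,\dots,\chi^n$ is non-negative
on ${\cal S}$ if and only if it is equal to
$$
\alpha\,c_n+\beta\,(c_1c_{n-1}-c_n)
$$
for some $\alpha,\beta\geqslant0$.

{\rm (b)} If $n\geqslant4$, each of $\chi^0,\dots,\chi^n$ takes both positive
and negative values on ${\cal S}$. In particular there exists $X\in{\cal S}$
with $\chi(X,\omega_X)<0$.

{\rm (c)} If $n=2$ or $3$, then $\chi^0$ is non-negative on ${\cal S}$, but
$\chi^1$ takes negative values.
\end{theor}

Generic vanishing was shown to fail in positive characteristic by Hacon and
Kov\'acs \cite{HK}, and for surfaces by Filipazzi \cite{Filipazzi}. Hacon and
Patakfalvi \cite{HP} proved a substitute which holds up to Frobenius
nilpotence. Building on it, Baudin \cite{Baudin} showed that
$\chi(X,\omega_X)\geqslant0$ for smooth varieties of maximal Albanese
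dimension which are weakly ordinary. As far as we know, it was an open
question whether this inequality holds without the last hypothesis.
Theorem \ref{chi} shows that it does not, even when the Albanese morphism is
a closed immersion.

Frobenius has long been used to violate inequalities from characteristic zero.
Szpiro \cite{Szpiro} obtained surfaces with unbounded ratio $c_1^2/c_2$ by
Frobenius base change in a family of curves, and Urz\'ua \cite{Urzua} proved
density results for this ratio. Frobenius pullbacks of tautological bundles
appear in the counterexamples of Lauritzen and Rao \cite{LR} to Kodaira
vanishing.

Our construction was suggested by the article \cite{PR} of Pink and R\"ossler.
They exploit the fact that the Adams operation $\psi^p$ and the Bott element
$\theta^p$, which in general only give virtual bundles, are represented by
actual bundles in characteristic $p$. We use the additional fact that the
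representative of $\psi^p(G)$ is globally generated whenever $G$ is. After a
fixed twist it therefore has sections with smooth zero schemes. When $\psi^p$
is iterated, the normal bundles of these zero schemes grow until the twist and
the ambient variety no longer matter.

Three limitations should be mentioned. We describe the closure of the set of
ratios of Chern numbers, and not the set itself. We do not decide the sign of
$\chi(X,\omega_X)$ for general threefolds of maximal Albanese dimension.
Finally, Q.~Zhang \cite{QZhang} conjectured (\ref{gv}) for all smooth complex
varieties with nef cotangent bundle. Our examples refute the analogue in
positive characteristic, but say nothing about the conjecture itself.

In Section \ref{zero} we prove two general position statements, which are
valid in any characteristic. In Section \ref{frob} we construct the varieties
$X_q$ and prove Theorem \ref{main} and Corollary \ref{cone}. Section \ref{rr}
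contains the Riemann-Roch computation which gives Theorem \ref{chi}.

\section{Zero schemes of general sections}
\label{zero}

Let $Y$ be a smooth variety of dimension $r+n$, with $r,n\geqslant1$. Let $L$
be a very ample line bundle on $Y$, and let $N$ be the tensor product of $L$
with a globally generated vector bundle of rank $r$. We regard
$V:=H^0(Y,N)$ as an affine space over $k$.

Let $\xi\subset Y$ be a closed subscheme of length $2$, or the first
infinitesimal neighbourhood of a closed point. Then
$H^0(Y,L)\to H^0(\xi,L|\xi)$ is surjective. Since $N$ is a quotient of a
direct sum of copies of $L$ and $\xi$ is affine, the restriction map
\begin{equation}
V\to H^0(\xi,N|\xi)
\label{restr}
\end{equation}
is surjective as well.

\begin{lemma}
\label{bertini}
The zero scheme of a general section of $N$ is a smooth variety of
dimension $n$.
\end{lemma}

\beginProof
Let $I\subset V\times Y$ be the scheme of pairs $(\sigma,y)$ with
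$\sigma(y)=0$. It is a vector bundle over $Y$, hence smooth and irreducible of
dimension $\dim V+n$. By (\ref{restr}), the differential $T_yY\to N|y$ of a
section vanishing at $y$ can be prescribed arbitrarily. The non-surjective
linear maps $k^{r+n}\to k^r$ form a subset of codimension $n+1$. Thus the
pairs with non-surjective differential form a closed subset of $I$ of
dimension $<\dim V$, which does not dominate $V$. Outside this subset the
morphism $I\to V$ is smooth of relative dimension $n$. In particular $I\to V$
is dominant. Being proper, it is surjective, and its general fibre is smooth
of pure dimension $n$.

It remains to prove connectedness. Let $K$ be the function field of $V$ and
$X_K$ the generic fibre of $I\to V$. By (\ref{restr}), the triples
$(\sigma,y,y')$ with $y\ne y'$ and $\sigma(y)=\sigma(y')=0$ form a vector
bundle over the complement of the diagonal in $Y\times Y$. They therefore form
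an irreducible scheme. Its generic fibre over $V$ is the complement of the
diagonal in $X_K\times_KX_K$, which is dense because $n\geqslant1$. Hence
$X_K\times_KX_K$ is irreducible. Now $K':=H^0(X_K,\CO_{X_K})$ is a finite
separable extension of $K$, and the ring of global functions on
$X_K\times_KX_K$ is $K'\otimes_KK'$. As this ring has no non-trivial
idempotents, we have $K'=K$. Since $V$ is normal, Zariski's connectedness
theorem shows that all the fibres of $I\to V$ are connected.
\endProof

\begin{lemma}
\label{embed}
Let $f:Y\to M$ be a smooth morphism onto a variety of dimension $>2n$. Then
the restriction of $f$ to the zero scheme of a general section of $N$ is a
closed immersion.
\end{lemma}

\beginProof
A proper morphism which is injective on closed points and on tangent vectors
is a closed immersion. It therefore suffices to show that a general section
vanishes on no subscheme $\xi$ of length $2$ contained in a fibre of $f$. Such
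subschemes are parametrized by the complement of the diagonal in $Y\times_MY$
and by the bundle of lines in $T_{Y/M}$. Both parameter spaces have dimension
at most
$$
2(r+n)-\dim M<2r.
$$
By (\ref{restr}), the sections vanishing on a given $\xi$ form a subspace of
codimension $2r$ in $V$. The union of these subspaces is thus not dense.
\endProof

The next lemma will give the ampleness of the cotangent bundle. It is a
variant of Bogomolov's construction by complete intersections in products, as
presented in \cite{Debarre}.

\begin{lemma}
\label{ample}
Let $C$ be a smooth curve of genus $\geqslant2$ and put $m:=4n+1$. Let
$X\subset C^m$ be a smooth subvariety such that the projection $X\to C^J$ is a
closed immersion for every subset $J\subset\{1,\dots,m\}$ with $2n+1$
elements. Then $\Omega_X$ is ample.
\end{lemma}

\beginProof
Let $U$ be the dual of $H^0(C,\Omega_C)$, and let $\bP(\cdot)$ denote spaces
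of lines. The canonical morphism $\varphi:C\to\bP(U)$ is finite. The $1$-forms
coming from the factors generate $\Omega_X$, so they define a morphism
$$
\Phi:\bP(T_X)\to\bP(U^m)
$$
with $\Phi^*\CO(1)=\CO(1)$, which is injective on each $\bP(T_xX)$. It
suffices to show that $\Phi$ has finite fibres.

Let $v=(v_j)$ be a non-zero tangent vector to $X$ at $x=(x_j)$, and write
$\Phi([v])=[(u_j)]$. Then $u_j\ne0$ if and only if $v_j\ne0$, and in this case
$[u_j]=\varphi(x_j)$. By hypothesis at most $2n$ of the $v_j$ vanish. So there
is a set $J$ of $2n+1$ indices with $u_j\ne0$. The point $\Phi([v])$
determines the $x_j$ for $j\in J$ up to finitely many choices, and these
determine $x$.
\endProof

\section{Proof of the approximation formula}
\label{frob}

From now on $k$ has characteristic $p>0$. Let $M$, $Z$ and $E$ be as in
Theorem \ref{main}. By \cite[Th. 4.1]{deJong} there is a generically finite
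surjective morphism from a smooth variety to $Z$. Pulling back $E$ multiplies
$\gamma(Z,E)$ by the degree of this morphism. We may therefore assume that $Z$
is smooth.

The first step is to express $\gamma(Z,E)$ in terms of a normal bundle. As
usual, the Chern classes, and hence $P(\cdot)$ for $P\in\Lambda_n$, are
extended to the Grothendieck group $K_0$ by multiplicativity of the total
Chern class.

\begin{lemma}
\label{normal}
There exist an integer $s\geqslant1$, a smooth variety $Z'$ of dimension $n+s$
and a globally generated vector bundle $G$ of rank $s$ on $Z'$ such that
$$
\int_{Z'}c_s(G)\,P(-G^\vee)=\int_ZP(E)
$$
for all $P\in\Lambda_n$.
\end{lemma}

\beginProof
Choose an exact sequence $0\to S\to\CO_Z^a\to E\to0$ in which $S$ has rank
$s\geqslant1$. Let $\pi:Z'\to Z$ be the bundle of hyperplanes in
$S\oplus\CO_Z$, and let $S'\subset\pi^*S\oplus\CO_{Z'}$ be the universal
hyperplane. As $S'$ is a subbundle of $\CO_{Z'}^{a+1}$, its dual $G$ is
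globally generated.

The second projection $S'\to\CO_{Z'}$ is a section of $G$. Its zero scheme is
the locus where $S'=\pi^*S$. This is the image of a section $\iota:Z\to Z'$ of
$\pi$, and it has codimension $s$. Thus $c_s(G)\cap[Z']=\iota_*[Z]$ by
\cite[Prop. 14.1]{Fulton}. Finally $\iota^*(-G^\vee)=-S=E-a$ in $K_0(Z)$, and
this element has the same Chern classes as $E$.
\endProof

Choose a smooth curve $C$ of genus $\geqslant2$ and set
$$
W:=M\times C^{4n+1},\qquad w:=\dim W,\qquad Y:=Z'\times W.
$$
Fix a very ample line bundle $L$ on $Y$. Write $\ell:=c_1(L)$, and let $d>0$
be the degree of $\ell^w$ on a fibre of $Y\to Z'$. The inverse image of $G$ on
$Y$ is again denoted by $G$. None of these choices depends on $q$.

For $q=p^e$ let $G_q$ be the pullback of $G$ by the $e$-th power of the
absolute Frobenius morphism of $Y$. This is a globally generated vector bundle
of rank $s$. Its class in $K_0(Y)$ is $\psi^q(G)$ (see \cite[Intro.]{PR}), so
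that
\begin{equation}
c_i(G_q)=q^i\,c_i(G).
\label{adams}
\end{equation}
The vector bundle
$$
N_q:=(G_q\oplus\CO_Y^w)\otimes L
$$
has rank $s+w=\dim Y-n$ and is of the type considered in Section \ref{zero}.
We define $X_q$ to be the zero scheme of a general section of $N_q$.

\begin{prop}
\label{geom}
The scheme $X_q$ is a smooth variety of dimension $n$ with ample cotangent
bundle, and the projection $X_q\to M$ is a closed immersion.
\end{prop}

\beginProof
Apply Lemma \ref{bertini}, and apply Lemma \ref{embed} to the projection from
$Y$ to $M$ and to the finitely many projections from $Y$ to $C^J$ with
$|J|=2n+1$. In particular $X_q\to C^{4n+1}$ is a closed immersion, whose image
satisfies the hypothesis of Lemma \ref{ample}.
\endProof

We now prove (\ref{approx}) with $b:=n+s$. The fundamental class of $X_q$ is
the top Chern class of $N_q$, and the conormal sequence shows that
$\Omega_{X_q}$ is the restriction of $\Omega_Y-N_q^\vee$ in $K_0$. For
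$P\in\Lambda_n$ we compute
\begin{eqnarray*}
\int_{X_q}P(\Omega_{X_q})
&=&\int_Y\ell^w\,c_s(G_q\otimes L)\,
   P\bigl(\Omega_Y-w\,L^\vee-G_q^\vee\otimes L^\vee\bigr)\\
&=&q^b\int_Y\ell^w\,c_s(G)\,P(-G^\vee)+O(q^{b-1})\\
&=&d\,q^b\int_{Z'}c_s(G)\,P(-G^\vee)+O(q^{b-1})\\
&=&d\,q^b\int_ZP(E)+O(q^{b-1}).
\end{eqnarray*}
The first equality is the projection formula for $X_q\hookrightarrow Y$. For
the second, observe that the factor following $\ell^w$ is a polynomial,
independent of $q$ and homogeneous of degree $b$, in $\ell$, the
$c_i(\Omega_Y)$ and the $c_i(G_q)$. By (\ref{adams}), its part of degree $j$
in the $c_i(G_q)$ is $q^j$ times a class independent of $q$. The part with
$j=b$ is found by setting $\ell$ and the $c_i(\Omega_Y)$ equal to zero, and is
therefore $q^bc_s(G)P(-G^\vee)$. The third equality is the projection formula
for $Y\to Z'$, and the fourth is Lemma \ref{normal}. Together with
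Proposition \ref{geom}, this proves Theorem \ref{main}.

{\bf Remark.} The Frobenius pullback of the section used in Lemma \ref{normal}
cuts out a thickening of $Z$ in $Z'$. The graded sheaf of this thickening is
the truncated symmetric algebra of $S$, which is the representative of
$\theta^p(S)$ constructed in \cite[Sec. 2]{PR}. One may think of $X_p$ as a
smooth substitute for this non-reduced scheme.

{\bf Proof of Corollary \ref{cone}.} In (a), the first set is contained in the
second, because $\Omega_X$ is a quotient of the trivial bundle $\Omega_A|X$.
Theorem \ref{main} with $M=A$ shows that the second is contained in the
closure of the first.

In (b), the condition is sufficient by (\ref{schur}). Conversely, suppose that
$P=\sum a_\lambda s_\lambda$ is non-negative on ${\cal S}$. Let $Q$ be the
universal quotient bundle on the Grassmannian of $n$-dimensional quotients of
$k^{2n}$. For each partition $\lambda$ of $n$ there is a Schubert variety
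$Z_\lambda$ of dimension $n$ with
$\int_{Z_\lambda}s_\mu(Q)=\delta_{\lambda\mu}$ for all $\mu$ (see
\cite[Sec. 14.6 and 14.7]{Fulton}). By (a) we have
$a_\lambda=\int_{Z_\lambda}P(Q)\geqslant0$.

The varieties $X_q$ have ample cotangent bundle, so the same arguments apply
to the corresponding subset of ${\cal S}$.
\endProof

\section{The Riemann-Roch numbers}
\label{rr}

Let $X$ be a smooth variety of dimension $n\geqslant2$, and let
$x_1,\dots,x_n$ be the Chern roots of $\Omega_X$. The Hirzebruch-Riemann-Roch
theorem gives
$$
\sum_{i=0}^n\chi^i(X)\,t^i=\int_X\prod_{j=1}^nf(x_j),\qquad
f(x):=x\,\frac{te^x-1}{e^x-1}.
$$
The part of degree $n$ of the product is unchanged if $f(x)$ is replaced by
$$
h(x):=\frac{f((t-1)x)}{t-1}
=1+\frac{1+t}{2}\,x+\sum_{j\geqslant1}\frac{B_{2j}}{(2j)!}\,(1-t)^{2j}x^{2j},
$$
where the $B_{2j}$ are the Bernoulli numbers. Since $h(0)=1$, the series $h$
defines a multiplicative characteristic class for bundles of any rank. Its
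part of degree $n$ is the element $T=\sum\chi^it^i$ of $\Lambda_n[t]$.

Expanding the product, we find that
\begin{equation}
T=\sum_{0\leqslant j\leqslant n/2}P_j\,g_j,\qquad
g_j:=(1+t)^{n-2j}(1-t)^{2j},
\label{expand}
\end{equation}
with $P_j\in\Lambda_n$. The first two coefficients are
\begin{equation}
P_0=\frac{c_n}{2^n},\qquad
P_1=\frac{c_1c_{n-1}-n\,c_n}{12\cdot2^{n-2}};
\label{lw}
\end{equation}
the second formula is a form of the identity of Libgober and Wood \cite{LW}.
The polynomials $g_j$ are linearly independent, so the $P_j$ and the $\chi^i$
span the same subspace of $\Lambda_n$.

\begin{lemma}
\label{signs}
Let $2\leqslant j\leqslant n/2$ and $\varepsilon=\pm1$. There is a globally
generated vector bundle $E$ on a variety $Z$ of dimension $n$ such that
$\varepsilon\int_ZP_j(E)>0$ and $\int_ZP_{j'}(E)=0$ for all $j'\ne j$.
\end{lemma}

\beginProof
Let $Z=\bP^{a_1}\times\dots\times\bP^{a_m}$ with $\sum a_i=n$, and let $E$ be
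the direct sum of the inverse images of the bundles $\CO(1)$ on the factors.
Then $\int_ZT(E)=h_{a_1}\cdots h_{a_m}$, where $h_a$ is the coefficient of
$x^a$ in $h$. We have
$$
h_1=\frac{1+t}{2},\qquad h_2=\frac{(1-t)^2}{12},\qquad
h_4=-\frac{(1-t)^4}{720}.
$$
Thus $h_1^{n-2j}h_2^j$ is a positive multiple of $g_j$, and
$h_1^{n-2j}h_2^{j-2}h_4$ is a negative multiple of $g_j$. Now compare with
(\ref{expand}).
\endProof

\begin{lemma}
\label{coeff}
Let $n\geqslant4$ and $0\leqslant i\leqslant n$. Then $t^i$ has a non-zero
coefficient in $g_j$ for some $j\geqslant2$.
\end{lemma}

\beginProof
By symmetry we may assume that $i\leqslant n/2$. The $g_j$ with $j\geqslant2$
span the space of all products $(1-t)^4g(t)$, where $g$ is a polynomial
satisfying $t^{n-4}g(1/t)=g(t)$. Put $a:=\min(i,\lfloor n/2\rfloor-2)$ and
consider the element
$$
(1-t)^4(t^a+t^{n-4-a})
$$
of this space. If $a=i$, the coefficient of $t^i$ in it is $1$ or $2$.
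Otherwise $a=\lfloor n/2\rfloor-2$, and $i-a$ is $1$ or $2$. For even $n$ the
element is then $2t^a(1-t)^4$, and the coefficient is $-8$ or $12$. For odd
$n$ it is $t^a(1-t)^4(1+t)$, and the coefficient is $-3$ or $2$.
\endProof

{\bf Proof of Theorem \ref{chi}.} Write a linear combination of the $\chi^i$
in the form $P=\sum a_jP_j$, and suppose that it is non-negative on
${\cal S}$. By Corollary \ref{cone} (a) it is non-negative on all globally
generated bundles. Lemma \ref{signs} then shows that $a_j=0$ for all
$j\geqslant2$. By (\ref{lw}) we therefore have
$$
P=\alpha\,c_n+\beta\,(c_1c_{n-1}-c_n)=\alpha\,s_{(n)}+\beta\,s_{(n-1,1)},
$$
where $\beta$ is a positive multiple of $a_1$. By Corollary \ref{cone} (b), an
element of this form is non-negative on ${\cal S}$ if and only if
$\alpha,\beta\geqslant0$. This proves (a).

For $P=\chi^i$ we may take $a_j$ to be the coefficient of $t^i$ in $g_j$. If
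$n\geqslant4$, Lemma \ref{coeff} shows that $a_j\ne0$ for some $j\geqslant2$.
So neither $\chi^i$ nor $-\chi^i$ is non-negative on ${\cal S}$, which
proves (b).

If $n=2$ or $3$, then $\chi^0$ is equal to $(c_1^2+c_2)/12$ or $c_1c_2/24$
respectively, and both are non-negative combinations of Schur polynomials. For
$P=\chi^1$ we have $a_1=n-4<0$, and hence $\beta<0$. This proves (c).
\endProof

{\bf Remark.} The simplest instance of Theorem \ref{main} is $Z=\bP^n$ and
$E=\CO(1)$. For $M=A$ it gives smooth subvarieties $X_q\subset A$ with ample
cotangent bundle for which $c_1^{n-2}c_2/c_1^n$ tends to $0$. Thus no
inequality of Miyaoka-Yau type holds on ${\cal S}$. For even $n$ they also
satisfy
$$
\lim_{q\to\infty}\ \frac{\chi(X_q,\omega_{X_q})}{c_1^n(X_q)}=\frac{B_n}{n!}.
$$
For $n=4$ the limit is $-1/720$. For $n=14$ we have $B_{14}=7/6$, so the
Severi inequality $c_1^n\geqslant2\cdot n!\cdot\chi(X,\omega_X)$ of
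\cite{Barja} and \cite{TZhang} also fails in every positive characteristic.

\end{document}
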